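\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\F{\mathbb F}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\E{\mathbb E}
\def\calB{\mathcal B}\def\calM{\mathcal M}\def\calO{\mathcal O}
\def\bfa{\mathbf a}\def\bfu{\mathbf u}\def\bfv{\mathbf v}
\def\bfx{\mathbf x}\def\bfz{\mathbf z}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}
\DeclareMathOperator{\Ht}{Ht}

\begin{document}
\title{Many sums or many products in prime fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract} We prove that, for each $b$, a set $A\subseteq\F_p$ of size at most a small
power of $p$ has at least $|A|^b$ sums of $(\log|A|)^\eps$ elements, or else at least $|A|^b$
products of boundedly many elements. This extends the Bourgain--Chang theorem to every
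prime field, except that the number of summands grows slowly instead of being bounded.
\end{abstract}
\maketitle

\section{Introduction}
A theorem of Bourgain and Chang asserts that a finite set of integers must grow beyond any
fixed power of its size under repeated addition or under repeated multiplication. For a
finite subset $A$ of a ring, write
$$hA=\{a_1+\dots+a_h:a_i\in A\}\quad\text{and}\quad A^{(k)}=\{a_1\cdots a_k:a_i\in A\}.$$
It is shown in \cite{BC} that for each $b$ there is a $k$ such that
\begin{equation}\label{1.1}
\max\{|kA|,|A^{(k)}|\}\ge |A|^b
\end{equation}
for all finite $A\subset\Z$. Mudgal \cite{Mud1} extended this to real sets by means of the
work of Gowers, Green, Manners and Tao \cite{GGMT}, and in that setting $b$ cannot grow
faster than $\log k/\log\log k$ (see \cite{BSSZ}).

Whether (\ref{1.1}) holds for subsets of $\F_p$ of size at most $p^{c(b)}$ is an open
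problem. The proofs in characteristic zero rest on unique factorisation or on the subspace
theorem, neither of which is available modulo $p$. Sum-product estimates in $\F_p$ go back to
Bourgain, Katz and Tao \cite{BKT}, and $k$-fold versions appear in \cite{BBS}. The
Szemer\'edi--Trotter theorem has recently been established over $\F_p$ by Lewko \cite{Lew}
and by Miao and Xie \cite{MX}, and iterating the argument of Elekes \cite{Ele} with this input
gives
$$\max\{|kA|,|A^{(k)}|\}\gg_k|A|^{3/2-2^{-k}}\qquad(|A|\le p^{1/2}).$$
We know of no published estimate for general sets in which the exponent is unbounded.

More is known for special sets. The exponent of $|kA|$ is unbounded when $A$ is close to a
multiplicative subgroup (see \cite{Shk}), but such arguments do not reach sparse subsets of
subgroups. On the additive side, multiplicative congruences may be lifted to characteristic
zero. This was done by Bourgain, Garaev, Konyagin and Shparlinski \cite{BGKS} for short
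intervals, and by Kerr, Mello and Shparlinski \cite{KMS} for generalised arithmetic
progressions of fixed rank. If all primes are to be covered, then the progression must have
size at most $p^c$, where $c$ tends to zero as the rank grows. The progressions relevant to
(\ref{1.1}), however, have unbounded rank.

In \S4 we obtain an arbitrarily large exponent, for all primes and for arbitrary sets of size
up to a fixed power of $p$.

\begin{theorem}\label{theorem1.1}
Let $b\ge1$ and $\eps>0$. There is a natural number $k=k(b,\eps)$ with the following
property. Whenever $p$ is prime, $A\subseteq\F_p$ satisfies $k\le|A|\le p^{1/k}$, and
$h\ge(\log|A|)^\eps$, one has
$$\max\{|hA|,|A^{(k)}|\}\ge|A|^b.$$
\end{theorem}

This falls short of (\ref{1.1}) in one respect: the number $h$ of summands is not bounded,
and we leave the case of bounded $h$ open. Theorem \ref{theorem1.1} is deduced from a
statement involving only two summands.

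\begin{theorem}\label{theorem1.2}
Let $b\ge1$. There is a natural number $k=k(b)$ with the following property. Suppose that
$Y\subseteq\F_p$ has cardinality $M$, where $k\le M\le p^{1/k}$, and that
\begin{equation}\label{1.2}
|Y+Y|\le M^{1+b/\log\log M}.
\end{equation}
Then every $A\subseteq Y$ with $|A|\ge M^{1/b}$ satisfies $|A^{(k)}|\ge M^b$.
\end{theorem}

In particular, such a set $Y$ meets each multiplicative subgroup of order less than $M^b$ in
fewer than $M^{1/b}$ elements. To obtain (\ref{1.1}) in full, it would suffice to replace
$b/\log\log M$ in (\ref{1.2}) by a small positive constant depending on $b$.

There is also a version for energies. Let $E_+^{(k)}(A)$ and $E_\times^{(k)}(A)$ count the
solutions, with all variables in $A$, of $a_1+\dots+a_k=a_1'+\dots+a_k'$ and of
$a_1\cdots a_k=a_1'\cdots a_k'$ respectively. Balog and Wooley \cite{BW} showed how to split
a set into parts of small additive and small multiplicative energy, with a fixed saving in the
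exponent, and Mudgal \cite{Mud2} obtained unbounded savings over the integers. In \S5 we
obtain unbounded savings modulo $p$.

\begin{theorem}\label{theorem1.3}
Let $b\ge1$ and $\eps>0$. There is a natural number $k=k(b,\eps)$ such that, whenever
$A\subseteq\F_p^\times$ satisfies $k\le|A|\le p^{1/k}$ and $h\ge(\log|A|)^\eps$, the set $A$
is a disjoint union $B\cup C$ with
$$E_+^{(h)}(B)\le|B|^{2h}|A|^{-b}\quad\text{and}\quad E_\times^{(k)}(C)\le|A|^{2k-b}.$$
\end{theorem}

The main new ingredient, proved in \S2, is an estimate of Bombieri--Pila type for a single
congruence in many variables.

\begin{theorem}\label{theorem1.4}
Let $d,D,L,m,r$ be natural numbers with $m\ge2r$, and let $p\ge(2dL)^{md}$ be prime. Let
$\phi\in\F_p[x_1,\dots,x_d]$ be a linear form, and let $g\in\F_p[u_1,\dots,u_D]$ have degree
at most $r$. Denote by $S\subseteq\F_p$ the set of values taken by $\phi(\bfx)$ at the integral
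solutions of
\begin{equation}\label{1.3}
\phi(\bfx)^m\equiv g(\bfu)\pmod p,\qquad |x_i|\le L,\quad |u_j|\le L.
\end{equation}
Then
$$|S|\le e^{O_m(d+D)}(2dL)^{1000r(d+D)/m}.$$
\end{theorem}

The point is that, when $d\le L$, the prime need only exceed a power of the volume $L^d$
that is independent of the rank $d$. The factor $r/m$ is of the correct order: if $r\mid m$,
$D=d$, $\phi(\bfx)=\sum x_iL^{i-1}$ and $g=\phi^r$, then $S$ contains every non-negative
integer smaller than $L^{rd/m}$. The theorem involves $(2dL)^d$ rather than $L^d$, so we can
afford only $d\ll\log M/\log\log M$ in our application. This is one source of the double
logarithm in (\ref{1.2}), the other being Lemma \ref{lemma3.1}.

Throughout, $p$ is a prime and logarithms are natural. For a multi-index $\alpha$, we write
$|\alpha|$ for the sum of its entries. We use Ruzsa's triangle inequality and covering lemma,
for which see \cite[Chapter 2]{TV}.

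\section{Powers in progressions of large rank}
In this section we prove Theorem \ref{theorem1.4} by a variant of the determinant method of
Bombieri and Pila \cite{BP}, phrased in terms of covolumes as in Bost's method of slopes. The
congruence makes certain polynomials divisible by high powers of $p$, as in the method of
Coppersmith \cite{Cop}. We do not lift (\ref{1.3}) to an equation. Instead, we approximate
$\phi$ by algebraic linear forms, to a precision that is a fractional power of $p$.

For a place $w$ of a number field $F$, let $|\cdot|_w$ extend the usual absolute value on
$\Q_w$, and put $e_w=[F_w:\Q_w]/[F:\Q]$. Suppose that $\calM\subset F^d$ is an
$\calO_F$-module containing $\calO_F^d$ with finite index. When $w$ is finite, let
$\|\cdot\|_w$ be the norm on $F_w^d$ given by
$\|\theta\|_w=\min\{|a|_w:\theta\in a\calM_w\}$, where $\calM_w=\calO_w\calM$. When $w$ is
infinite, let $\|\cdot\|_w$ be the standard Hermitian norm. The height relative to $\calM$ is
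$$\Ht(\theta)=\prod_w\|\theta\|_w^{e_w}.$$
It is unchanged if $F$ is replaced by a finite extension $F'$, and $\calM$ by
$\calO_{F'}\calM$. We require the absolute form of Minkowski's theorem, due to Zhang
\cite{Zha} and, with a weaker constant, to Roy and Thunder \cite{RT}.

\begin{lemma}\label{lemma2.1}
Suppose that $[\calM:\calO_F^d]=P^{[F:\Q]}$. Then there is a non-zero vector $\theta$, defined
over a finite extension of $F$, with $\Ht(\theta)<2\sqrt d\,P^{-1/d}$.
\end{lemma}

\begin{proof} In the language of \cite[\S1.6]{BoC}, the Hermitian vector bundle $\calM$ has
slope $d^{-1}\log P$, and its stable upper degree is the supremum of $-\log\Ht(\theta)$.
Zhang's theorem, as recorded there, states that the latter is at least the maximal slope
minus $\frac12\log d$.
\end{proof}

We now adopt the hypotheses of Theorem \ref{theorem1.4}, and may assume that $\phi\ne0$. Let
$t$ be the largest integer for which $P=p^{1/t}$ is at least $(2dL)^d$. Then $t\ge m$, and
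\begin{equation}\label{2.1}
(2dL)^d\le P\le(2dL)^{2d},\qquad P^m\le p.
\end{equation}
Let $\bfz\in\Z^d$ be a lift of the coefficient vector of $\phi$, let $\pi$ be an algebraic
number with $\pi^t=p$, and for number fields $F$ containing $\pi$ take heights relative to
$$\calM=\calO_F^d+\calO_F\pi^{-1}\bfz.$$
Since $p/\pi$ is integral, this module does not depend on the choice of lift.

\begin{lemma}\label{lemma2.2}
There exist a number field $F$ containing $\pi$, a primitive sublattice $\Psi\subseteq\Z^d$,
and a basis $\theta_1,\dots,\theta_{d'}$ of $\Psi\otimes F$, such that
$\Ht(\theta_i)<(\sqrt d\,L)^{-1}$ for each $i$. Moreover, the lift $\bfz$ may be chosen in
$\Psi$.
\end{lemma}

\begin{proof} As $\bfz\not\equiv0\pmod p$, we have $\calM/\calO_F^d\cong\calO_F/(\pi)$, a
group of order $P^{[F:\Q]}$. By Lemma \ref{lemma2.1} and (\ref{2.1}), there is a non-zero
$\theta$ with $\Ht(\theta)<(\sqrt d\,L)^{-1}$. We take its field of definition $F$ to be
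Galois over $\Q$. The conjugates of $\pi$ differ from $\pi$ by roots of unity, so $\calM$ is
Galois invariant, and all conjugates of $\theta$ have the same height. Their span is defined
over $\Q$, and so equals $\Psi\otimes F$ for a primitive sublattice $\Psi$. We select the
basis from among these conjugates.

By the product formula, the height formed with the maximum norm at every place is at least
$1$. Since $\Ht(\theta)<1$, there is a place $w$ at which $\|\theta\|_w$ is smaller than the
maximum norm, and necessarily $w\mid p$. Thus some multiple of $\theta$ lies in
$\calM_w\setminus\calO_w^d$, and has the shape $\bfa+a_0\bfz$ with $\bfa\in\calO_w^d$ and
$|a_0|_w>1$. If $\bfv\in\Z^d$ is orthogonal to $\Psi$, then $\theta\cdot\bfv=0$, whence
$|\bfz\cdot\bfv|_w<1$ and $p\mid\bfz\cdot\bfv$. The primitive lattices $\Psi$ and $\Psi^\perp$
reduce modulo $p$ to spaces that are each other's annihilators. It follows that $\bfz$ is
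congruent to a vector of $\Psi$.
\end{proof}

Our second auxiliary result produces, from any injective integer-valued function on a large
set, many small functions satisfying few polynomial relations.

\begin{lemma}\label{lemma2.3}
For each integer $\lambda\ge2$ there is a $c=c(\lambda)\in(0,1)$ with the following property.
Let $\zeta:S\to\Z$ be injective, and suppose that $|S|\ge(c\rho)^{-n}$, where $n$ is a natural
number and $0<\rho\le1$. Then there exist $T\subseteq S$ with $|T|=\lambda^n$, real numbers
$\xi_i,\omega_i$, and functions $\delta_i:T\to\Z$, such that the functions
$$\eta_i=\xi_i\zeta+\omega_i-\delta_i\qquad(1\le i\le n)$$
map $T$ into $[0,\rho]$, and the monomials $\eta_1^{\kappa_1}\cdots\eta_n^{\kappa_n}$ with
$0\le\kappa_i<\lambda$ span a subspace of $\R^T$ of dimension at least $(\lambda/4)^n$.
\end{lemma}

\begin{proof} Let $\ell_a$ $(0\le a<\lambda)$ be the Lagrange interpolation polynomials for the
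nodes $a/\lambda$. Choose $0<\sigma<1/\lambda$ so small that, on each interval
$I_a=[a/\lambda,a/\lambda+\sigma]$, one has $\ell_a\ge2^{-1/2}$ and
$\sum_{a'}\ell_{a'}^2\le2$. Put $c=\sigma/(2\lambda)$.

Select $\xi,\omega\in[0,1)^n$ independently and uniformly at random. The points
$\zeta(s)\xi+\omega$ $(s\in S)$ are uniformly distributed and pairwise independent in
$(\R/\Z)^n$. By Chebyshev's inequality, they all miss a given box
$\rho I_{a_1}\times\dots\times\rho I_{a_n}$ with probability at most
$|S|^{-1}(\rho\sigma)^{-n}\le(2\lambda)^{-n}$. We may therefore fix $\xi$ and $\omega$ so that
each of these $\lambda^n$ disjoint boxes contains the point attached to some $s_\bfa\in S$.
Let $T$ be the set of the $s_\bfa$, and put $\delta_i=\lfloor\xi_i\zeta+\omega_i\rfloor$.

The square matrix with entries $\prod_i\ell_{a_i'}(\eta_i(s_\bfa)/\rho)$ has trace at least
$2^{-n/2}\lambda^n$, and the sum of the squares of its entries is at most $2^n\lambda^n$. The
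rank of a real matrix is at least the square of the first quantity divided by the second.
Hence this matrix has rank at least $(\lambda/4)^n$, and the lemma follows.
\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.4}]
For each $s\in S$, fix a solution of (\ref{1.3}) with $\phi(\bfx)=s$, and regard $\bfx$ and
$\bfu$ as functions on $S$. With $\bfz\in\Psi$ as in Lemma \ref{lemma2.2}, put
$\zeta=\bfz\cdot\bfx$. This function is injective, since $\zeta(s)\equiv s\pmod p$. Write
$$\lambda=500m^2,\qquad n=(d+D)\lceil\log(2\lambda)\rceil,\qquad\mu=\lfloor(m-1)/r\rfloor,$$
so that $r\mu<m$ and $\mu\ge m/(2r)$. If $|S|\le c(\lambda)^{-n}$, we are done. Otherwise
define $\rho<1$ by $|S|=(c\rho)^{-n}$, and apply Lemma \ref{lemma2.3}. From now on all
functions are restricted to $T$. Our task is to bound $\rho$ from below.

Put $\psi_i=\theta_i\cdot\bfx$, and give the monomial $\psi^\alpha\delta^\kappa u^\nu$ the
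weight $|\alpha|+2|\kappa|+\mu|\nu|$. Let $E_j\subseteq F^T$ be the span of the monomials of
weight at most $j$. This space is unchanged if the $\theta_i$ are replaced by a basis of
$\Psi$, so it is spanned by the lattice $\Lambda_j=E_j\cap\Z^T$. Note that
$\Lambda_i\Lambda_j\subseteq\Lambda_{i+j}$ and $\zeta\in\Lambda_1$. Let $V_j\ge1$ be the
covolume of $\Lambda_j$ in its real span, with the conventions $\Lambda_{-1}=0$ and
$V_{-1}=1$. The group $G_j=\Lambda_j/\Lambda_{j-1}$ is free, and has covolume $V_j/V_{j-1}$ in
the quotient Euclidean norm.

Order the monomials by weight, and then lexicographically. Let $\calB$ be the finite set of
monomials that are not, as functions on $T$, linear combinations of earlier ones. Every
divisor of a member of $\calB$ lies in $\calB$, and the set $\calB_j$ of members of weight
$j$ gives a basis of $G_j\otimes F$.

Let $f=\psi^\alpha\delta^\kappa u^\nu$ have weight $j$. We estimate the norm $\|f\|_w$ of its
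class in $G_j\otimes F_w$, using the maximum norm relative to a basis of $G_j$ when $w$ is
finite, and the quotient Hermitian norm when $w$ is infinite. Write
$\Theta_w=\prod_i\|\theta_i\|_w^{\alpha_i}$. If $w$ is finite and $w\nmid p$, then
$\calM_w=\calO_w^d$, and the primitivity of $\Psi$ gives
\begin{equation}\label{2.2}
\|f\|_w\le\Theta_w.
\end{equation}

Suppose next that $w\mid p$. Lift $g$ to an integral polynomial of degree at most $r$. Then
$g(\bfu)\in\Lambda_{m-1}$, because $r\mu<m$. By (\ref{1.3}), the function
$(\zeta^m-g(\bfu))/p$ is integer-valued, and so lies in $\Lambda_m$. Thus
$\zeta^m\in p\Lambda_m+\Lambda_{m-1}$, and consequently
\begin{equation}\label{2.3}
\zeta^l\Lambda_{j-l}\subseteq p^{\lfloor l/m\rfloor}\Lambda_j+\Lambda_{j-1}\qquad(0\le l\le j).
\end{equation}
Since $\bfz\in\Psi$ and $\Psi$ is primitive, a vector of $\Psi\otimes F_w$ lying in $\calM_w$
belongs to $\Psi\otimes\calO_w+\calO_w\pi^{-1}\bfz$. After scaling each $\theta_i$ to have norm
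$1$, therefore, the function $f$ becomes an $\calO_w$-linear combination of elements of the
sets $\pi^{-l}\zeta^l\Lambda_{j-l}$. By (\ref{2.1}), one has
$|\pi^{-l}p^{\lfloor l/m\rfloor}|_w\le P^{l-m\lfloor l/m\rfloor}\le P^m$. Hence (\ref{2.3})
yields
\begin{equation}\label{2.4}
\|f\|_w\le P^m\Theta_w.
\end{equation}

Finally, suppose that $w$ is infinite. We have $\delta_i+\eta_i\in\Lambda_1\otimes\R$, whereas
$\delta_i$ has weight $2$. Thus $f$ has the same class as $\psi^\alpha(-\eta)^\kappa u^\nu$.
Since $|\psi_i|_w\le\sqrt d\,L\|\theta_i\|_w$ on $T$, it follows that
\begin{equation}\label{2.5}
\|f\|_w\le\lambda^{n/2}(\sqrt d\,L)^{|\alpha|}\rho^{|\kappa|}L^{|\nu|}\Theta_w.
\end{equation}

Let $\Delta\in F^\times$ be the determinant of $\calB_j$ relative to a basis of $G_j$. The
product of the norms $\|f\|_w$ over $f\in\calB_j$ is at least $|\Delta|_w$ at the finite
places. By Hadamard's inequality, it is at least $|\Delta|_wV_j/V_{j-1}$ at the infinite
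places. The product formula, the bounds (\ref{2.2}), (\ref{2.4}) and (\ref{2.5}), and Lemma
\ref{lemma2.2} now give
$$\log(V_j/V_{j-1})\le\sum_{f\in\calB_j}\bigl(m\log P+\tfrac12n\log\lambda+|\nu|\log L
-|\kappa|\log(1/\rho)\bigr).$$
Put $q=e^{-1/\lambda}$, multiply by $q^j$, and sum over $j\ge0$. The left hand side becomes
$(1-q)\sum_jq^j\log V_j$, which is non-negative. Write $Z=\sum_jq^j|\calB_j|$, and let $\E$
denote expectation when each member of $\calB_j$ has probability $q^j/Z$. Then
\begin{equation}\label{2.6}
\E|\kappa|\,\log(1/\rho)\le\E|\nu|\,\log L+m\log P+\tfrac12n\log\lambda.
\end{equation}

It remains to estimate the two expectations. Since $\calB$ is closed under taking divisors,
the probability that $\nu_i\ge l$ is at most $q^{\mu l}$. Hence
\begin{equation}\label{2.7}
\E|\nu|\le D/(e^{\mu/\lambda}-1)\le D\lambda/\mu\le2rD\lambda/m.
\end{equation}
Next, since $\eta_i\in\Lambda_2\otimes\R$, Lemma \ref{lemma2.3} shows that
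$\dim E_{2n\lambda}\ge(\lambda/4)^n$, and so $Z\ge e^{-2n}(\lambda/4)^n\ge(\lambda/30)^n$. By
extending the sum from $\calB$ to all monomials, we find that
$$\E\,q^{500|\kappa|}\le Z^{-1}(1-q)^{-d-D}(1-q^{500})^{-n}
\le(30/\lambda)^n(2\lambda)^{d+D}(\lambda/250)^n\le e^{-n},$$
where we have used $(2\lambda)^{d+D}\le e^n$ and $30e^2<250$. Jensen's inequality therefore
gives $\E|\kappa|\ge n\lambda/500$. On substituting this bound, together with (\ref{2.1}) and
(\ref{2.7}), into (\ref{2.6}), we arrive at
$$n\log(1/\rho)\le\frac{1000rD}m\log L+\frac{2d}m\log(2dL)+O(n).$$
Since $\log|S|=n\log(1/\rho)+O_m(n)$ and $n\ll_md+D$, the theorem follows.
\end{proof}

\section{Covering sets with few sums}
We next cover a set satisfying (\ref{1.2}) by few progressions to which Theorem
\ref{theorem1.4} applies. Raghavan's form \cite{Rag} of the Freiman--Ruzsa theorem is not
quite enough here, since it gives $M^{O(b)}$ translates and rank $O(b\log M)$. We therefore
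give a variant of the entropy argument in \cite[\S\S3--4]{Rag}, which itself builds on
\cite{GGMT}. Both the use of a minimising pair and the passage to a set through Pinsker's
inequality follow those papers.

In this section $b\ge1$ and $0<\beta<1/4$ are fixed, and implicit constants may depend on
them. The set $Y\subseteq\F_p$ satisfies (\ref{1.2}), its cardinality $M$ is sufficiently
large, and we put $L=\lceil\log M\rceil$ and $K=M^{b/\log\log M}$.

\begin{lemma}\label{lemma3.1}
There is a set $Y'\subseteq Y$ with $|Y'|\ge\frac14M^{1-2\beta}$ for which the $L^2$-fold
sumset of $Y'-Y'$ has at most $M^{O(1)}$ elements.
\end{lemma}

\begin{proof} Write $H$ for Shannon entropy and $I$ for mutual information. For independent
random variables $X$ and $W$ in $\F_p$, put
$$J(X,W)=H(X+W)-H(W)=I(X;X+W).$$
By the data processing inequality, this quantity does not increase when a further independent
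variable is added to $W$. Let $\gamma=b/(\beta\log\log M)$. By compactness, we may choose
independent $Y$-valued variables $X$ and $X'$ minimising
$$\tau=H(X+X')-(1+\gamma)\overline H,\qquad\text{where}\quad
\overline H=\tfrac12\bigl(H(X)+H(X')\bigr).$$
Uniform variables show that $\tau\le\log K-\gamma\log M$. Since
$\overline H\le H(X+X')$ and $\overline H\le\log M$, it follows that
\begin{equation}\label{3.1}
\overline H\ge(1-\beta)\log M\quad\text{and}\quad H(X+X')-\overline H\le\log K.
\end{equation}

Suppose that $X,X',W,W'$ are independent. Conditionally on the values of $X+W$ and $X'+W'$,
the variables $X$ and $X'$ remain independent and $Y$-valued. On averaging the minimality of
$\tau$ over these values, we obtain
$$I\bigl(X+X';(X+W,X'+W')\bigr)\le\tfrac12(1+\gamma)\bigl(J(X,W)+J(X',W')\bigr),$$
and hence, by data processing,
\begin{equation}\label{3.2}
J(X+X',W+W')\le\tfrac12(1+\gamma)\bigl(J(X,W)+J(X',W')\bigr).
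\end{equation}

Let $U_j$ be a sum of $j$ independent copies of $X+X'$. The increments
$\Delta_j=H(U_j)-H(U_{j-1})$ are non-increasing. Taking $W$ and $W'$ to be copies of $X'$ and
$X$ in (\ref{3.2}), we see from (\ref{3.1}) that $\Delta_2\le(1+\gamma)\log K$. Now take $W$ to
be a copy of $U_{j-1}$, and $W'$ a sum of independent copies of $U_{j-1}$ and $X$. Then
$J(X,W)+J(X',W')=\Delta_j$, while the left hand side of (\ref{3.2}) is at least $\Delta_{2j}$.
Thus $\Delta_{2j}\le\frac12(1+\gamma)\Delta_j$, and so
$$2^i\Delta_{2^i}\le2(1+\gamma)^i\log K\qquad(i\ge1).$$
Let $s$ be the least integer with $2^s\ge L^6$, so that $(1+\gamma)^s\ll1$. Put
$\Delta=\Delta_{2^s}$, and from now on let $W$ be a copy of $U_{2^s}$ independent of $X$ and
$X'$. Then
\begin{equation}\label{3.3}
\Delta\ll L^{-5}\quad\text{and}\quad H(W)\le H(U_1)+O(s\log K)\ll\log M.
\end{equation}

By symmetry we may suppose that $H(X)\ge(1-\beta)\log M$. One has
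$J(X,W)\le J(X+X',W)\le\Delta$. Moreover, $J(X,W)$ is the average of the relative entropy
$D_{\mathrm{KL}}(a+W\,\|\,X+W)$ when $a$ has the distribution of $X$. Let $Y'$ consist of those
$a\in Y$ for which this relative entropy is at most $2\Delta$. Then $X\in Y'$ with probability
at least $\frac12$, whence
$$H(X)\le\log2+\tfrac12\log|Y'|+\tfrac12\log M.$$
This gives the required lower bound for $|Y'|$.

By Pinsker's inequality, translation by an element of $Y'-Y'$ moves the distribution of $W$ by
at most $2\sqrt\Delta$ in total variation. Translation by a sum $v$ of $L^2$ such elements
therefore moves it by at most $\frac14$, in view of (\ref{3.3}). Let $\Omega$ be the set of
values taken by $W$ with probability at least $e^{-4H(W)}$. Then $|\Omega|\le M^{O(1)}$, and
Markov's inequality shows that $W\in\Omega$ with probability at least $\frac34$. Hence, with
positive probability, both $W$ and $v+W$ lie in $\Omega$. Thus $v\in\Omega-\Omega$, and the
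lemma follows.
\end{proof}

By an \emph{$L$-progression of rank $d$} we mean a set
$\{\phi(\bfx):\bfx\in\Z^d,\ |x_i|\le L\}$, where $\phi$ is a linear form over $\F_p$. The next
step is the usual argument with dissociated sets, as in \cite{TV2}.

\begin{lemma}\label{lemma3.2}
The set $Y$ is covered by at most $M^{3\beta}$ $L$-progressions of a common rank
$d\ll\log M/\log\log M$.
\end{lemma}

\begin{proof} Put $V=Y'-Y'$, and choose $v_1,\dots,v_l\in V$, with $l$ maximal, such that the
sums $\sum n_iv_i$ with $0\le n_i\le L$ are distinct. Since $0\in V$, Lemma \ref{lemma3.1}
shows that $(L+1)^{\min\{l,L\}}\le M^{O(1)}$. Thus $\min\{l,L\}\ll\log M/\log\log M$, and this
minimum must be $l$. By maximality, each $v\in V$ satisfies a relation $n_0v=\sum n_iv_i$ with
$1\le n_0\le L$ and $|n_i|\le L$. As $L<p$, the set $V$ is covered by $L$ progressions of rank
$l$, one for each $n_0$. By Ruzsa's covering lemma, $Y$ is covered by at most
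$|Y+Y'|/|Y'|\le4KM^{2\beta}$ translates of $V$. A translation may be absorbed by one further
generator, and $4KLM^{2\beta}\le M^{3\beta}$. The lemma follows with $d=l+1$.
\end{proof}

\section{Many sums or many products}
We now combine the two preceding sections. The link between them is that, if the product sets
of $A$ remain small, then many $m$-th powers of elements of $A$ lie in a single dilate of
$A^{(r)}$, for some $r$ far smaller than $m$.

\begin{proof}[The proof of Theorem \ref{theorem1.2}]
We take $k$, and hence also $M$, sufficiently large in terms of $b$. By Lemma \ref{lemma3.2}
with $\beta=1/(12b)$, there is a set $A_0\subseteq A\setminus\{0\}$, with
$|A_0|\ge M^{1/(2b)}$, contained in a single $L$-progression. Let $\phi$ be the associated
linear form and $d$ the rank. Then $d\ll_b\log M/\log\log M$, and so $(2dL)^d\le M^{c_1}$ for
some $c_1=c_1(b)\ge1$. Define
$$R=\lceil10^5bc_1\rceil,\qquad I=\lceil8b^2\rceil,\qquad r_0=1,\qquad r_{i+1}=r_i+Rr_i^2.$$
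We may assume that $k\ge c_1r_I$.

Suppose that $|A^{(k)}|<M^b$. The numbers $|A_0^{(j)}|$ are non-decreasing, so for some $i<I$
one has $|A_0^{(r_{i+1})}|\le M^{1/(8b)}|A_0^{(r_i)}|$. Put $r=r_i$, $m=Rr^2$ and
$X=A_0^{(r)}$. Both $A_0^{(m)}\cdot X$ and $X\cdot X$ have at most $M^{1/(8b)}|X|$ elements.
Ruzsa's triangle inequality in $\F_p^\times$ therefore gives
$$|A_0^{(m)}/X|\le\frac{|A_0^{(m)}\cdot X|\,|X\cdot X|}{|X|}\le M^{1/(4b)}|X|.$$
Hence some $a\in\F_p^\times$ is equal to $y^m/x$ for at least $M^{1/(4b)}$ pairs
$(y,x)\in A_0\times X$, and these pairs have distinct values of $y$.

Each such $y$ lies in the set $S$ of Theorem \ref{theorem1.4}, formed with $D=rd$ and
$g(\bfu_1,\dots,\bfu_r)=a\phi(\bfu_1)\cdots\phi(\bfu_r)$. That theorem applies, because
$p\ge M^k\ge M^{c_1m}\ge(2dL)^{md}$. Since $m$ and $r$ are bounded in terms of $b$, we deduce
that
$$M^{1/(4b)}\le e^{O_b(d)}M^{1000c_1r(r+1)/m}\le e^{O_b(d)}M^{1/(50b)}.$$
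But $d=o(\log M)$, so this is impossible for large $M$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.1}]
Write $N=|A|$, which we may assume to be large, and suppose that $|hA|<N^b$. Let $s$ be the
largest integer with $2^s\le h$, so that $s\ge\eps\log\log N$. For some $i<s$, the sumset
$Y=2^iA$ satisfies $|Y+Y|\le N^{b/s}|Y|$. Its cardinality $M$ lies between $N$ and $N^b$, so
that $\log\log M\le2\log\log N$. Thus (\ref{1.2}) holds with $b'=\max\{b,2b/\eps\}$ in place of
$b$, and $N\ge M^{1/b'}$. A translate of $Y$ contains $A$. If $k'$ is the number attached to
$b'$ by Theorem \ref{theorem1.2}, and $k\ge bk'$, then $k'\le M\le p^{1/k'}$. We conclude that
$|A^{(k)}|\ge|A^{(k')}|\ge M^{b'}\ge N^b$.
\end{proof}

\section{Energies of high order}
It remains to prove Theorem \ref{theorem1.3}. We remove additively structured pieces one at a
time, as in \cite[\S3]{BW}. The pieces are supplied by the weighted
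Balog--Szemer\'edi--Gowers lemma of Bourgain and Gamburd \cite{BG}, in the form given in
\cite{Tao}.

\begin{lemma}\label{lemma5.1}
There is an absolute constant $c_0\ge1$ with the following property. Let $\nu$ be a symmetric
probability measure on a finite abelian group, and suppose that
$\|\nu*\nu\|_2\ge\|\nu\|_2/K$, where $K\ge2$. Then there is a translate $Y$ of a
$K^{c_0}$-approximate subgroup with $|Y|\le K^{c_0}\|\nu\|_2^{-2}$ and $\nu(Y)\ge K^{-c_0}$.
\end{lemma}

\begin{lemma}\label{lemma5.2}
Let $B$ be a non-empty subset of a finite abelian group, let $s$ be a natural number, and let
$K\ge2$. Suppose that $E_+^{(n)}(B)\ge|B|^{2n}K^{-s}$ for some $n\ge2^{s+1}$. Then there is a
set $Y$ with
$$|B\cap Y|\ge K^{-c_0}|B|,\qquad|Y|\le K^{s+c_0},\qquad|lY|\le K^{c_0l}|Y|\quad(l\ge1).$$
\end{lemma}

\begin{proof} The numbers $a_j=E_+^{(j)}(B)/|B|^{2j}$ are non-increasing and at most $1$, so
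$a_{2^{i+1}}\ge a_{2^i}/K$ for some $1\le i\le s$. Let $\nu$ be the distribution of an
alternating sum of $2^i$ independent uniform elements of $B$. Then $\nu$ is symmetric,
$\|\nu\|_2^2=a_{2^i}\ge K^{-s}$ and $\|\nu*\nu\|_2^2=a_{2^{i+1}}$. Apply Lemma \ref{lemma5.1}.
On fixing all but the first summand, we find a translate of the resulting set that contains
at least $K^{-c_0}|B|$ elements of $B$. The bound for $|lY|$ follows from the definition of an
approximate subgroup.
\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.3}]
Write $N=|A|$. We may assume that both $N$ and $\log p/\log N$ are large in terms of $b$ and
$\eps$. Put $s=\lfloor\eps\log\log N\rfloor$, so that $2^{s+1}\le h$. Begin with $B_0=A$, and
suppose that $B_{j-1}$ has been defined. We stop if
$$E_+^{(h)}(B_{j-1})\le|B_{j-1}|^{2h}N^{-b}\quad\text{or}\quad|B_{j-1}|<N^{1/2},$$
taking $B=B_{j-1}$ if the first inequality holds, and $B=\emptyset$ if only the second does.
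Otherwise, we apply Lemma \ref{lemma5.2} with $K=N^{b/s}$ to obtain a set $Y_j$, and put
$A_j=B_{j-1}\cap Y_j$ and $B_j=B_{j-1}\setminus A_j$. Since $K=N^{o(1)}$, we have
$$N^{1/3}\le|A_j|\le|Y_j|\le N^{b+1}\quad\text{and}\quad|Y_j+Y_j|\le N^{2c_0b/s}|Y_j|.$$
In particular the process terminates, and $C=A\setminus B$ is the disjoint union of the sets
$A_j$ and a set of fewer than $N^{1/2}$ elements.

Each $Y_j$ satisfies (\ref{1.2}) with $b$ replaced by some $b'=b'(b,\eps)$, which we take to be
at least $4(b+2)$. By Theorem \ref{theorem1.2}, there is a $k_0=k_0(b,\eps)$ such that
\begin{equation}\label{5.1}
|U^{(k_0)}|\ge N^{b+2}\quad\text{whenever $U\subseteq A_j$ and $|U|\ge N^{1/4}$}.
\end{equation}
Put $s_0=\lceil12c_0(k_0+1)(b+1)\rceil$ and $n=2^{s_0+1}$. We claim that
\begin{equation}\label{5.2}
E_\times^{(n)}(A_j)\le|A_j|^{2n}N^{-b-1}.
\end{equation}
If not, then Lemma \ref{lemma5.2}, applied in $\F_p^\times$ with $s_0$ in place of $s$ and
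$K=N^{(b+1)/s_0}$, provides a set $U\subseteq A_j$ with $|U|\ge N^{1/4}$ and
$|U^{(k_0)}|\le K^{c_0(k_0+1)}N^{b+1}<N^{b+2}$. This contradicts (\ref{5.1}).

The quantity $E_\times^{(n)}(C)^{1/(2n)}$ is the $L^{2n}$-norm of the Fourier transform, on
$\F_p^\times$, of the indicator function of $C$. The triangle inequality and (\ref{5.2})
therefore give
$$E_\times^{(n)}(C)^{1/(2n)}\le N^{1/2}+N^{-(b+1)/(2n)}\sum_j|A_j|\le2N^{1-(b+1)/(2n)}.$$
For large $N$ it follows that $E_\times^{(n)}(C)\le N^{2n-b}$. Finally, for $k\ge n$ one has
$E_\times^{(k)}(C)\le N^{2k-2n}E_\times^{(n)}(C)\le N^{2k-b}$. Since $B$ satisfies the required
bound by construction, the proof is complete.
\end{proof}

\end{document}
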